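\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\rHH}{\overline{\mathrm{HH}}}
\newcommand{\KhR}{\mathrm{KhR}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1:}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\coker}{coker}

\title{The Soergel category and $sl(N)$ link homology, for large $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

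\begin{document}

\begin{abstract}
For each link, we show that the Poincar\'e polynomials of its unreduced
$sl(N)$ homologies are specializations of one rational function in three
variables, as soon as $N$ is large. This was conjectured by Gukov, Schwarz and
Vafa. We also show that the normalized $sl(N)$ concordance invariants of a knot
converge to the $S$-invariant of its HOMFLY-PT homology. Therefore $S$ is a
concordance homomorphism and bounds the slice genus.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{KhR1} Khovanov and Rozansky associated to each link $L$ a sequence of
bigraded vector spaces, its $sl(N)$ homologies. We write $\KhR_N(L;q,t)$ for
their Poincar\'e polynomials. Gukov, Schwarz and Vafa \cite{GSV} interpreted
these spaces in terms of BPS states and predicted that finitely many integers
govern all of them for large $N$. For a link with $\ell$ components, the
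prediction is that there is a ``superpolynomial''
$\mathcal P_L\in\bZ[a^{\pm1},q^{\pm1},t^{\pm1}]$ with
\begin{equation}\label{eq:gsv}
\KhR_N(L;q,t)=\frac{\mathcal P_L(q^N,q,t)}{(q-q^{-1})^{\ell}}
\qquad\text{for }N\gg0 .
\end{equation}
The conjecture is discussed further in \cite{DGR} for knots and in \cite{GIKV}
for links.

In \cite{DGR} Dunfield, Gukov and Rasmussen proposed an analogue for the
\emph{reduced} homology of \emph{knots}, which Rasmussen \cite{Ra} proved. He
constructed spectral sequences from the HOMFLY-PT homology \cite{KhR2} to the
$sl(N)$ homologies. In the reduced theory of a knot the first page is
finite-dimensional, so they degenerate for large $N$. In the unreduced theory
the first page is infinite-dimensional and the limit is not, so there are
non-zero differentials for every $N$. To our knowledge \eqref{eq:gsv} has
remained open, even for knots. We prove it for all links in
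Theorem~\ref{thm:gsv}.

A second question about large $N$ concerns concordance. From Gornik's
deformation \cite{Go} of $sl(N)$ homology, Lobb \cite{Lo1,Lo2} and Wu
\cite{Wu1} obtained slice genus bounds $s_N$. Rasmussen's spectral sequence for
$N=1$ yields a similar looking integer $S$, whose existence was predicted in
\cite{DGR}. Lewark \cite{Le} bounded $s_N$ in terms of the degrees occurring in
HOMFLY-PT homology. Chandler and Gorsky \cite{CG} computed $S$ for a table of
knots with up to eleven crossings and compared it with the $s_N$. In
Theorem~\ref{thm:S} we show that, for every knot, $s_N-(N-1)S$ is eventually
constant. It follows that $S$ is a concordance homomorphism and a slice genus
bound, of which we know no earlier proof.

Our starting point is the idea of Mackaay and Vaz \cite{MV}. They mapped the
Soergel category, which does not depend on $N$, to all the categories of
$sl(N)$ foams. Then they detected its morphisms for large $N$ by closing them
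off to polynomials in the dots, on which $N$ only imposes the relations
$x_i^N=0$. Khovanov, Robert and Wagner \cite{KRW} have since extended this to a
2-equivalence. We use closures in all degrees, including those which grow with
$N$. This reduces \eqref{eq:gsv} to a statement about the Hilbert series of
$M/(x_1^N,\dots,x_n^N)M$ for finitely many modules $M$ independent of $N$. Such
series resemble Hilbert--Kunz functions \cite{Mo} and in general do not have
the required form. We show that they do if the vector fields
$\sum_ix_i^{p+1}\partial/\partial x_i$ lift to $M$. For our modules the lifts
come from Khovanov and Rozansky's action of the Witt algebra \cite{KhR3}.

We work over $\bC$ and with uncolored links, and we obtain no explicit bound on
how large $N$ must be in \eqref{eq:gsv}. The results we need from link homology
are all stated below, though familiarity with \cite{Kh} and \cite{Ra} will
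help.

Section~\ref{sec:soergel} collects what we need about Soergel bimodules.
Section~\ref{sec:slN} recalls $sl(N)$ homology and describes it by closures.
The new algebraic result, Proposition~\ref{prop:hilb}, occupies
Section~\ref{sec:conn}, and the two theorems are proved in
Section~\ref{sec:limit}.

\section{Soergel bimodules and Rouquier complexes}\label{sec:soergel}

Fix $n\geq1$ and let $R=\bC[x_1,\dots,x_n]$, with $\deg x_i=1$. The $q$-degree
is twice the degree, and we write Hilbert series in the variable $z=q^2$. Put
\[
J_N=(x_1^N,\dots,x_n^N)\subset R,\qquad
L_p=\sum_i x_i^{p+1}\frac{\partial}{\partial x_i}\quad(p\geq0).
\]
On a bimodule, $x_i$ and $x_i'$ denote the left and the right action. Let
$B_i=R\otimes_{R^{i}}R$, where $R^i$ consists of the polynomials symmetric in
$x_i$ and $x_{i+1}$. Soergel bimodules are the summands of sums of shifted
tensor products of the $B_i$. A symmetric polynomial acts on them in the same
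way from both sides.

The Rouquier complex $(F,d_F)$ of a braid word \cite{Ro} is the tensor product
of
\[
F(\sigma_i)=\bigl[B_i\xrightarrow{1\mapsto1}R\bigr],\qquad
F(\sigma_i^{-1})=\bigl[R\xrightarrow{1\mapsto x_i-x'_{i+1}}B_i\{-1\}\bigr]
\]
over its letters, with $R$ in homological degree $0$. Throughout, the word has
$n$ strands, writhe $w$ and closure $L$.

\begin{defn}
Let $A$ be a commutative algebra equipped with derivations $L_0,L_1,\dots$. A
\emph{connection} on an $A$-module $M$ is a sequence of additive maps
$\nabla_p\colon M\to M$ with
$\nabla_p(ry)=L_p(r)y+r\nabla_p(y)$. If $M$ is graded, $\nabla_p$ must be
homogeneous of the same degree as $L_p$. No commutation relations are required.
\end{defn}

Connections pass to stable submodules and their quotients. They also pass to
extensions of scalars along maps commuting with the $L_p$. If a free module
maps onto $M$, a connection on $M$ lifts to it: choose lifts on a basis and use
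the Leibniz rule. The lift preserves the kernel.

\begin{lem}[Khovanov--Rozansky \cite{KhR3}]\label{lem:witt}
The terms of $F$ carry operators $\nabla_p$ which commute with $d_F$ and are
connections for both actions of $R$.
\end{lem}

\begin{proof}
Since $L_p$ preserves $R^i$, it acts on $B_i$ as a derivation. Take
$\nabla_p=L_p$ on all terms of $F(\sigma_i^{\pm1})$ except $B_i\{-1\}$, where
we take $L_p-\sum_{k=0}^px_i^k(x'_{i+1})^{p-k}$. The latter operator kills
$x_i-x'_{i+1}$, so the $\nabla_p$ commute with the differentials. Extend to
tensor products by the Leibniz rule.
\end{proof}

The Hochschild cohomology $\HH^j(M)$ of a bimodule $M$ is the cohomology in
exterior degree $j$ of
\[
M\otimes\Lambda(\xi_1,\dots,\xi_n),\qquad d_+=\sum_i(x_i-x_i')\xi_i .
\]
Thus $\HH^0(M)=\Hom(R,M)$ is the set of central elements of $M$, and $\HH^n(M)$
is $\underline M=M/\sum_i(x_i-x_i')M$. On $\HH(M)$ we have $x_i=x_i'$.

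\begin{thm}[Rasmussen \cite{Ra}, see also \cite{WW}]\label{thm:free}
For a Soergel bimodule $M$, each $\HH^j(M)$ is a free $R$-module of finite rank.
\end{thm}

By \cite{Kh}, the homology of $(\HH(F),d_F)$ is the unreduced HOMFLY-PT
homology of $L$. Variables $x_i$ belonging to the same component of $L$ act on
it in the same way \cite{Ra}.

\section{$sl(N)$ homology}\label{sec:slN}

\subsection{The Koszul model}

For a polynomial $W$ put
\[
W_i=\frac{W(x_i)-W(x_i')}{x_i-x_i'},\qquad
d_W=\sum_iW_i\frac{\partial}{\partial\xi_i}.
\]
For a Soergel bimodule $M$ we have
$d_+d_W+d_Wd_+=\sum_i(W(x_i)-W(x_i'))=0$. We need two cases. In the first the
ground ring is $\Bbbk=\bC$ and $W'=X^N$. In the second $\Bbbk=\bC[\lambda]$,
with $\deg\lambda=N$, and $W'=X^N-\lambda$. Let $H_W(M)$ be the homology of
$M\otimes\Lambda(\xi)\otimes\Bbbk$ with respect to $d_++d_W$.

We use the standard fact that $H_W(F)$, with the differential induced by $d_F$,
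is the Khovanov--Rozansky complex of the closed braid for the potential $W$;
see \cite{We}, \cite[Section 5]{Ra} and \cite[Section 3]{BGHW}. The class of a
central element of degree $e$ has $q$-degree $2e+(N-1)(w-n)$. In the first case
we write $H_N$ for $H_W$. The homology of $H_N(F)$ is the unreduced $sl(N)$
homology of $L$.

We need a form of the acyclicity lemma in which the modules need not be
finitely generated. A sequence is \emph{weakly regular} on $T$ if each member
is injective on the quotient of $T$ by the previous ones.

\begin{lem}[Peskine--Szpiro \cite{PS}]\label{lem:acyc}
Let $(A,\fp)$ be a Noetherian local ring and $T$ an $A$-module with a weakly
regular sequence of length $c$ in $\fp$. Let $0\to G_c\to\dots\to G_0$ be a
complex of finite sums of copies of $T$. If $H_i(G)$ is supported at $\fp$ for
all $i>0$, then $H_i(G)=0$ for all $i>0$.
\end{lem}

\begin{proof}
The local cohomology $H^k_\fp(T)$ vanishes for $k<c$. Suppose $i>0$ is maximal
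with $H_i(G)\ne0$. Then $G_c\to\dots\to G_i$ resolves $G_i/dG_{i+1}$, so
$H^k_\fp(G_i/dG_{i+1})=0$ for $k<i$. But $H^0_\fp(G_i/dG_{i+1})$ contains
$H_i(G)$.
\end{proof}

The next statement is essentially due to Rasmussen \cite{Ra}.

\begin{lem}\label{lem:res}
For a Soergel bimodule $M$, the complex $(\HH(M)\otimes\Bbbk,d_W)$ is a free
resolution of $H_W(M)$ over $R\otimes\Bbbk$, naturally in $M$. Hence $H_W(F)$
is quasi-isomorphic to $(\HH(F)\otimes\Bbbk,d_F+d_W)$.
\end{lem}

\begin{proof}
Multiplication by $\xi_i$ acts on $\HH(M)$, where
$d_W\xi_i+\xi_id_W=W'(x_i)$. So the homology of $d_W$ is killed by a regular
sequence of length $n$. If it were non-zero for some $j>0$, we could localize
at a minimal prime of the support of the part with $j>0$. This would contradict
Theorem~\ref{thm:free} and Lemma~\ref{lem:acyc}. Hence the spectral sequence
from $H(\HH(M)\otimes\Bbbk,d_W)$ to $H_W(M)$ is concentrated in $j=0$, and the
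inclusion of the central elements induces an isomorphism from the cokernel of
$d_W$ in $\HH^0(M)\otimes\Bbbk$ to $H_W(M)$.
\end{proof}

The resolution is graded if each $\xi_i$ is given degree $N$.

\subsection{Closures}

\begin{prop}\label{prop:closure}
For a Soergel bimodule $M$, the space $H_N(M)$ is naturally isomorphic to the
image of $\Hom(R,M)\to\underline M/J_N\underline M$.
\end{prop}

\begin{proof}
Write $P_j=\HH^j(M)$, $H=H_N(M)$ and $J=J_N$. The map in question is induced by
$\omega=\xi_1\cdots\xi_n\colon P_0\to P_n$. For $y\in P_1$ we have
$\omega y=0$, and applying $d_W$ gives $\omega\,d_Wy\in JP_n$. So the map
factors through $H$, and it is enough to show that its image has dimension
$\dim H$.

Let $E=R\otimes\Lambda(\xi)$ be the Koszul resolution of $R/J$. Multiplication
$E\otimes_RP_0\to P$ is a map of free resolutions lifting the surjection
$P_0/JP_0\to H$. On $R/J$-modules the functor $\Tor_n^R(-,R/J)$ is isomorphic
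to the identity, as one sees by resolving the second argument. So the induced
map
\[
\omega P_0/J\omega P_0=\Tor_n^R(P_0/JP_0,R/J)\longrightarrow
\Tor_n^R(H,R/J)\subset P_n/JP_n ,
\]
whose source is computed in $E\otimes_RP_0$, has image
$\Tor_n^R(H,R/J)\cong H$.
\end{proof}

The dual of the free module $\underline M$ is $\Hom(M,R)$. So a morphism
$R\to M$ vanishes in $H_N(M)$ exactly when all its closures $R\to M\to R$ lie
in $J_N$. This is the test by which morphisms are detected in \cite{MV}.

\section{Modules with a connection}\label{sec:conn}

Let $\bK=\bC(\nu)$, where the indeterminate $\nu$ stands for $N$, and let
$R_\bK=\bK[x_1,\dots,x_n]$. The $L_p$ act $\bK$-linearly. In this section the
ground ring of a Tor group is $R_\bK$ unless another one is indicated.

\subsection{Diagonal ideals}

Call an ideal of $R_\bK$ \emph{diagonal} if it is generated by some of the
forms $x_i$ and $x_i-x_j$. The quotient is a polynomial ring
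$\bK[y_1,\dots,y_r]$, in which each $x_i$ becomes zero or one of the $y_k$. For
a prime $\fp$, let $I(\fp)$ be the largest diagonal ideal contained in $\fp$.

\begin{lem}\label{lem:supp}
If a finitely generated $R_\bK$-module has a connection, the minimal primes of
its support are diagonal.
\end{lem}

\begin{proof}
The annihilator is stable under the $L_p$ by the Leibniz rule. In
characteristic zero, every minimal prime $\fp$ over it is then stable too
\cite{Se}. So the $L_p$ act on the fraction field of $R_\bK/\fp$. In this field
the coordinates $y_1,\dots,y_r$ of $R_\bK/I(\fp)$ are distinct and non-zero.
The matrix $(L_py_k)=(y_k^{p+1})$, $0\leq p<r$, is therefore invertible. The
field has $r$ independent $\bK$-derivations, so its transcendence degree is at
least $r$. This forces $\fp=I(\fp)$.
\end{proof}

\begin{lem}\label{lem:tor}
Let $T$ be an $R_\bK$-module with $\Tor_{>0}(R_\bK/I,T)=0$ for all diagonal
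ideals $I$. Then $\Tor_{>0}(M,T)=0$ for every finitely generated
$R_\bK$-module $M$ with a connection.
\end{lem}

\begin{proof}
Suppose not. Let $\fp$ be minimal in the support of $\Tor_{>0}(M,T)$ and let
$c$ be the height of $I(\fp)$.

The connection lifts step by step to a free resolution of $M$. It then passes
to the dual complex and to each $\Ext^i(M,R_\bK)$. Every prime in the support
of this module has height at least $i$. So if $\fp$ lies in that support,
Lemma~\ref{lem:supp} shows that $\fp$ contains a diagonal ideal of height at
least $i$, and $i\leq c$. Hence $M_\fp$ has a finite free resolution of length
at most $c$.

Generate $I(\fp)$ by $c$ independent forms of type $x_i$ or $x_i-x_j$. Each
initial segment generates a diagonal ideal, so by hypothesis the sequence is
weakly regular on $T$. Apply Lemma~\ref{lem:acyc} to the resolution tensored
with $T_\fp$. We get $\Tor_{>0}(M,T)_\fp=0$, a contradiction.
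\end{proof}

\subsection{Powers with a generic exponent}

We want a ring independent of $N$ which contains the $x_i^N$ and their divided
differences. We build it from twisted de Rham cohomology, as used for
hypergeometric integrals \cite{AK}. Let $u$ be a variable of degree $1$ and put
\[
f=u\prod_{i=1}^n(u-x_i),\qquad O=R_\bK[u,f^{-1}],\qquad
\delta g=\frac{\partial g}{\partial u}+\frac{\nu g}{u},\qquad \cE=O/\delta O .
\]
For $m\geq0$ let $O_m=f^{-m}R_\bK[u]$, and for $m\geq1$ let $\cE_m$ be its
image in $\cE$.

For $g\in O$ and $N\gg0$, set $\nu=N$ and let $\ev_N(g)\in R$ be the
coefficient of $u^{-1}$ in the expansion of $u^Ng$ at $u=\infty$. Since
$u^N\delta g$ is a derivative, $\ev_N(g)$ depends only on the class of $g$ in
$\cE$ for $N\gg0$. The class $X_i\in\cE_1$ of $1/(u-x_i)$ satisfies
$\ev_N(X_i)=x_i^N$.

Let $L_p$ act on $O$ with $L_pu=0$. It commutes with $\delta$ and gives a
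connection on $\cE$.

\begin{lem}\label{lem:E}
Let $m\geq1$.
\begin{enumerate}
\item $\cE_m$ is free over $R_\bK$ with basis $u^kf^{-m}$, $0\leq k<n$.
\item For $N\gg0$, $\ev_N$ sends this basis to a regular sequence in $R$.
\item $\cE_m$ is stable under the $L_p$, and $L_pX_i=\nu x_i^pX_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $g$ has a pole of order $k\geq1$ along a linear factor of $f$, then
$\delta g$ has a pole of order exactly $k+1$ there. Hence
$\cE_m=O_m/\delta O_{m-1}$. For $k\geq0$ we have
\begin{equation}\label{eq:rec}
\delta(u^kf^{1-m})=f^{-m}\,u^k\Bigl((k+\nu)\frac fu-(m-1)
\frac{\partial f}{\partial u}\Bigr).
\end{equation}
The polynomial multiplying $f^{-m}$ has degree $k+n$ in $u$. Its leading
coefficient $k+\nu-(m-1)(n+1)$ is a unit of $\bK$, and (1) follows.

(2) The polynomial $e_k=\ev_N(u^kf^{-m})$ is the coefficient of
$v^{N+k+1-m(n+1)}$ in $\prod_i(1-x_iv)^{-m}$. Take $N\geq m(n+1)$. By
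\eqref{eq:rec} with $\nu=N$, every $e_k$ with $k\geq0$ lies in
$(e_0,\dots,e_{n-1})$. At a common zero of $e_0,\dots,e_{n-1}$ the series
$\prod_i(1-x_iv)^{-m}$ is thus a polynomial in $v$, so all $x_i$ vanish. We
have $n$ homogeneous polynomials of positive degree with no other common zero,
so they form a regular sequence.

(3) The class of $L_pg$ is also represented by
\[
L_pg+\delta(u^{p+1}g)=\Bigl(L_p+u^{p+1}\frac{\partial}{\partial u}\Bigr)g
+(\nu+p+1)u^pg .
\]
The vector field in brackets sends $f$ to a multiple of $f$, so this operator
preserves $O_m$. The formula for $L_pX_i$ follows from
$\delta\bigl(u/(u-x_i)\bigr)=\nu/(u-x_i)-x_i/(u-x_i)^2$.
\end{proof}

Similar regular sequences of residues occur in the theory of rational Cherednik
algebras \cite{CE}.

Let $\cA_m$ and $\cA$ be the symmetric algebras of $\cE_m$ and $\cE$ over
$R_\bK$. Then $\cA$ is the increasing union of the Noetherian polynomial rings
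$\cA_m$, and the $L_p$ extend to derivations of all of them. We grade them by
affine functions $jN+e$, with $j,e\in\bZ$. The class in $\cE$ of an element of
$O$ of degree $e$ has degree $N+e+1$, and $R_\bK$ keeps its grading. We call
$j$ the \emph{weight}.

From now on, modules over these rings are graded and maps are homogeneous. A
map $D\colon G_1\to G_0$ of free modules of finite rank specializes, for
$N\gg0$, to a map $D_N\colon G_{1,N}\to G_{0,N}$ of graded free $R$-modules.

To treat all these specializations together we use a ring of germs, much as
ultraproducts are used in \cite{DS} to obtain uniform bounds. A \emph{germ} is
a sequence indexed by $N$, considered up to changing finitely many terms. For a
germ $d=(d_N)$ of integers with $|d_N|=O(N)$, let $\cG_d$ be the space of germs
$(r_N)$ with $r_N\in R$ homogeneous of degree $d_N$. Then
$\cG=\bigoplus_d\cG_d$ is a graded ring, and $\ev$ makes it a graded
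$\cA$-algebra. Passing to germs is exact. So for a complex $G$ of free
$\cA$-modules of finite rank,
\begin{equation}\label{eq:germ}
H_i(G\otimes_\cA\cG)_d=\{\text{germs of elements of }H_i(G_N)_{d_N}\}.
\end{equation}

\begin{lem}\label{lem:flat}
Let $Y'$ be a finitely generated $\cA_m$-module with a connection and let
$Y=Y'\otimes_{\cA_m}\cA$. Then $\Tor^\cA_{>0}(Y,\cG)=0$.
\end{lem}

\begin{proof}
Put $T=\cG/\cE\cG$.

\step{Diagonal ideals} The Koszul complex $\Lambda\cE\otimes_{R_\bK}\cG$ is the
direct limit of the complexes $\Lambda\cE_m\otimes_{R_\bK}\cG$. By
Lemma~\ref{lem:E}(2) and \eqref{eq:germ} it is a resolution of $T$. Likewise
$\Lambda\cE\otimes_{R_\bK}\cA$ is a flat resolution of $R_\bK=\cA/\cE\cA$.
Therefore
\begin{equation}\label{eq:T}
R_\bK\otimes^{\mathbf L}_\cA\cG\simeq T .
\end{equation}

Let $I$ be diagonal, with $R_\bK/I=\bK[y_1,\dots,y_r]$. By \eqref{eq:germ},
applied to the Koszul complex of $I$, we have $\Tor_{>0}(R_\bK/I,\cG)=0$, and
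$\cG/I\cG$ is the ring of germs for the variables $y_k$. Since $\Lambda\cE$ is
flat, $\Tor(R_\bK/I,T)$ is the homology of
$\Lambda(\cE/I\cE)\otimes\cG/I\cG$.

Modulo $I$, inverting $f$ is the same as inverting $u\prod_k(u-y_k)$. So
$\cE/I\cE$, with its evaluation, is the module $\cE$ for the variables $y_k$.
The first paragraph, with $r$ in place of $n$, now gives
$\Tor_{>0}(R_\bK/I,T)=0$. (For $r=0$ we have $\cE/I\cE=0$.)

\step{One weight} Let $Y_j$ be the part of $Y$ of weight $j$, viewed as the
$\cA$-module $Y_{\geq j}/Y_{>j}$. It is the direct limit of the weight $j$
parts of the modules $Y'\otimes\cA_{m'}$. Each of these is a finitely generated
$R_\bK$-module with a connection. By \eqref{eq:T} and Lemma~\ref{lem:tor},
\[
\Tor_{>0}^\cA(Y_j,\cG)=\Tor_{>0}(Y_j,T)=0 .
\]

\step{All weights} The weights of $Y$ are bounded below. Hence
$\Tor_i^\cA(Y_{\geq j},\cG)\to\Tor_i^\cA(Y,\cG)$ is onto for all $j$ and all
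$i>0$. Given $d$, choose $j$ with $d_N\leq(j-1)N$ for $N\gg0$. The module
$Y_{\geq j}$ has a free resolution whose generators have degrees $j'N+e$ with
$j'\geq j$. For each of them $\cG_{d-j'N-e}=0$. So
$\Tor_i^\cA(Y_{\geq j},\cG)_d=0$.
\end{proof}

\subsection{Hilbert series}

\begin{lem}\label{lem:syz}
Let $C>0$. Let $D\colon G_1\to G_0$ be a map of free $\cA_m$-modules of finite
rank whose cokernel has a connection. After increasing $m$, there is another
such map $D'\colon G_2\to G_1$ with $DD'=0$, such that for $N\gg0$ the image of
$D'_N$ equals $\ker D_N$ in all degrees $\leq CN$.
\end{lem}

\begin{proof}
For each $k\geq m$, choose a map $D^k$ from a free $\cA_k$-module of finite
rank to $G_1\otimes\cA_k$ with image $\ker(D\otimes\cA_k)$. Its cokernel is the
kernel of $G_0\otimes\cA_k\to(\coker D)\otimes\cA_k$, so it has a connection.
Let $Z^k_N$ be the image of $D^k_N$. For each $k$ we have
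\begin{equation}\label{eq:chain}
Z^m_N\subset\dots\subset Z^k_N\subset\ker D_N\qquad\text{for }N\gg0 .
\end{equation}

Suppose no $D^k$ has the required property. Then there are
$N_m<N_{m+1}<\cdots$ such that, for $N=N_k$, \eqref{eq:chain} holds and some
homogeneous $y_N\in\ker D_N$ of degree at most $CN$ lies outside $Z^k_N$. For
the other $N$ take $y_N=0$, in degree $0$. The germ $y$ lies in
$\ker(D\otimes\cG)$.

By the vanishing of $\Tor_1$ in Lemma~\ref{lem:flat}, $y$ is a finite
$\cG$-linear combination of elements of $\ker(D\otimes\cA)$. These elements are
all defined over some $\cA_{k_0}$. Thus $y_N\in Z_N^{k_0}$ for $N\gg0$, which
is false for $N=N_k$ with $k\geq k_0$.
\end{proof}

\begin{prop}\label{prop:hilb}
Let $M$ be a finitely generated graded $R$-module with a connection. There is a
Laurent polynomial $B$ in two variables, with integer coefficients, such that
\[
\Hilb(M/J_NM)=\frac{B(z^N,z)}{(1-z)^n}\qquad\text{for }N\gg0 .
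\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:E}(3), the module $M\otimes_R\cA_1/(X_1,\dots,X_n)$ has a
connection. Present it by the relations of $M$ together with the multiples of
the generators by the $X_i$. This presentation specializes to one of $M/J_NM$.

Apply Lemma~\ref{lem:syz} repeatedly with $C=n+\frac12$. We obtain a complex
$G_{n+1}\to\dots\to G_0$ of free modules of finite rank over some $\cA_m$. For
$N\gg0$ its specialization $G_N$ is exact at $G_1,\dots,G_n$ in degrees
$\leq CN$. It can be made exact there by adding generators of degree $>CN$, so
\[
\Tor_i^R(M/J_NM,\bC)=H_i(G_N\otimes_R\bC)
\qquad\text{in degrees}\leq CN,\text{ for }i\leq n .
\]

For $N\gg0$, a matrix entry of $G$ survives in $G_N\otimes_R\bC$ only if its
degree is the zero function, in which case it lies in $\bK$. The rank of a
matrix over $\bK$ is unchanged by setting $\nu=N\gg0$. So the alternating sum
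of the Hilbert series of the $H_i(G_N\otimes_R\bC)$, $i\leq n$, is
$\sum b_{j,e}z^{jN+e}$, a finite sum with integer coefficients independent of
$N$.

The corresponding sum for the Tor groups is $(1-z)^n\Hilb(M/J_NM)$. This is a
Laurent polynomial of degree at most $nN+O(1)$, hence at most $CN$. The two
sums agree in degrees $\leq CN$. For $N\gg0$ it is therefore equal to
$\sum_{j\leq n}b_{j,e}z^{jN+e}$.
\end{proof}

Some hypothesis on $M$ is needed. For $M=\bC[x_1,x_2,x_3]/(x_1+x_2+x_3)$ the
dimension of $M/J_NM$ is $\lceil3N^2/4\rceil$, which is not eventually a
polynomial in $N$.

\section{The large $N$ limit}\label{sec:limit}

\subsection{The superpolynomial}

We can now prove our main result.

\begin{thm}\label{thm:gsv}
For every oriented link $L$ with $\ell$ components there is a unique
$\mathcal P_L\in\bZ[a^{\pm1},q^{\pm1},t^{\pm1}]$ such that
\[
(q-q^{-1})^\ell\,\KhR_N(L;q,t)=\mathcal P_L(q^N,q,t)
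\]
for all sufficiently large $N$. In particular, in each homological degree the
dimension of the $sl(N)$ homology of $L$ is eventually a polynomial in $N$.
\end{thm}

\begin{proof}
Uniqueness is clear. The last claim follows from the formula by differentiating
$\ell$ times at $q=1$. We may ignore the overall shift $q^{(N-1)(w-n)}$, which
is a monomial in $q^N$ and $q$.

\step{Rationality} The operators of Lemma~\ref{lem:witt} descend to a
connection on $\underline{F}^i$, because $x_k^{p+1}-(x_k')^{p+1}$ is a multiple
of $x_k-x_k'$. For the same reason they preserve central elements. Let
$U^i\subset\underline F^i$ be the image of $\Hom(R,F^i)$. The modules
\[
M_0^i=\underline F^i,\qquad M_1^i=\underline F^i/U^i,\qquad
M_2^i=\underline F^i/d_FU^{i-1}
\]
have connections and do not depend on $N$. Put
$h^i_k=\Hilb(M^i_k/J_NM^i_k)$.

By Proposition~\ref{prop:closure}, $H_N(F^i)$ has Hilbert series
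$h_0^i-h_1^i$, and its subspace of boundaries has Hilbert series $h_0^i-h_2^i$.
The $i$-th homology therefore has Hilbert series
$h_2^i-h_1^i-h_0^{i+1}+h_2^{i+1}$. By Proposition~\ref{prop:hilb}, for $N\gg0$
this is a finite sum
\begin{equation}\label{eq:sum}
\sum_jz^{jN}\frac{b_j(z)}{(1-z)^n},\qquad b_j\in\bZ[z^{\pm1}].
\end{equation}
It remains to show that each $b_j$ is divisible by $(1-z)^{n-\ell}$.

\step{Growth} Choose one variable on each component of $L$. Let $R'\subset R$
be the ring they generate, and $J'\subset R'$ the ideal generated by their
$N$-th powers. The bounded complex $(\HH(F),d_F)$ is free over $R'$, and its
homology is finitely generated over $R'$. So it is homotopy equivalent to a
free complex of finite total rank $\rho$. Modulo $J'$ its homology has
dimension at most $\rho N^\ell$. Filtering by Hochschild degree, we get the
same bound for $(\HH(F)/J'\HH(F),d_F+d_W)$.

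By Lemma~\ref{lem:res}, the last complex is quasi-isomorphic to the tensor
product of $H_N(F)$ with the Koszul complex of $J'$. Since $J'$ kills $H_N(F)$,
this is a sum of $2^\ell$ shifted copies of $H_N(F)$. So the $sl(N)$ homology
of $L$ has dimension $O(N^\ell)$.

\step{The denominator} Let $\pi_j(d)$ be the polynomial giving the coefficient
of $z^d$ in $b_j(z)/(1-z)^n$ for $d\gg0$. There is a constant $c$ such that,
for $jN+c\leq d\leq(j+1)N-c$, the coefficient of $z^d$ in \eqref{eq:sum} is
\[
p_j(d,N)=\sum_{k\leq j}\pi_k(d-kN).
\]
Suppose $p_j\ne0$ has total degree $e$ and top homogeneous part $\bar p_j$. The
sum of $|p_j(d,N)|$ over this range is asymptotic to
$N^{e+1}\int_j^{j+1}|\bar p_j(s,1)|\,ds$, and the integral is positive. These
coefficients are dimensions, so the growth bound gives $e<\ell$. Hence
$\pi_j(d-jN)=p_j-p_{j-1}$ has degree less than $\ell$. This means that
$b_j(z)/(1-z)^n$ has a pole of order at most $\ell$ at $z=1$.
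\end{proof}

\subsection{The $S$-invariant}

From now on $L=K$ is a knot. We first recall the two invariants to be compared.

For $W'=X^N-\lambda$, the complex $H_W(F)$ is free over $\bC[\lambda]$ and
becomes Gornik's filtered complex at $\lambda=1$ \cite{Go,Wu2}. The integer
$s_N(K)$ is determined by the condition that the lowest $q$-degree of a
non-torsion homology class is $s_N(K)-N+1$. For $N\geq2$ it is a homomorphism
on the smooth concordance group, with $|s_N(K)|\leq2(N-1)g_4(K)$ and
$s_N(K)=2(N-1)g_4(K)$ for positive knots \cite{Lo1,Lo2,Wu1}. Here $g_4$ is the
smooth slice genus, and our sign is opposite to that of \cite{Lo2}.

Put $\eta_i=\xi_i-\xi_1$ for $2\leq i\leq n$. Since $\sum_i(x_i-x_i')=0$ on
Soergel bimodules, we have $d_+=\sum_{i\geq2}(x_i-x_i')\eta_i$. Let $\rHH(M)$
be the cohomology of $d_+$ on $(M/x_1M)\otimes\Lambda(\eta)$. Both $x_1$ and
$x_1'$ act on it as zero. For any polynomial $W$ define
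\[
\bar d_W=\sum_{i\geq2}(W_i-W_1)\frac{\partial}{\partial\eta_i},\qquad
\bar C_W=(\rHH(F),d_F+\bar d_W).
\]
An element of exterior degree $j$ with coefficients of degree $e$ is given the
gradings
\[
A=2j+(w-n+1),\qquad Q=2e-(w-n+1).
\]
The homology $V$ of $(\rHH(F),d_F)$ is the reduced HOMFLY-PT homology of $K$,
and it is finite-dimensional \cite{Kh,Ra}. The filtration of $\bar C_W$ by $A$
gives Rasmussen's spectral sequence for the potential $W$. For $W=X^2/2$ the
homology of $\bar C_W$ is one-dimensional \cite{Ra}. By definition, $S(K)$ is
the least filtration level containing a cycle which represents a generator
\cite{DGR,CG}.

The next lemma comes from the Morse lemma. The coordinate change in its proof
is an integrated form of Lemma~\ref{lem:witt}.

\begin{lem}\label{lem:morse}
If $W(0)=W'(0)=0$ and $W''(0)\neq0$, then the homologies of $\bar C_W$ and
$\bar C_{X^2/2}$ are isomorphic as spaces filtered by $A$.
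\end{lem}

\begin{proof}
Write $W=\varphi^2/2$ with $\varphi\in X\bC[[X]]$ and $\varphi'(0)\ne0$.
Replace every module by the product of its homogeneous parts. This commutes
with the homologies of $d_+$ and $d_F$ and leaves $V$ unchanged. So it does not
change the spectral sequences or their limits.

A completed tensor product of the $B_i$ is a quotient of a power series ring,
by relations saying that certain pairs of variables have the same symmetric
functions. Substituting every variable into $\varphi$ therefore defines a ring
automorphism $\Phi$. It commutes with the differential of $F(\sigma_i)$, and it
multiplies $x_i-x'_{i+1}$ by a unit. Dividing by that unit on the term
$B_i\{-1\}$ gives an automorphism of $F(\sigma_i^{-1})$. The tensor product of
these maps is a $\Phi$-semilinear automorphism $\Psi$ of the completion of $F$,
which descends modulo $x_1$.

The divided differences $\varphi_i$ are units. Extend $\Psi$ by
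$\eta_i\mapsto\varphi_i^{-1}\eta_i$, so that it commutes with $d_F$ and $d_+$.
Put $v_i=(\varphi(x_i)+\varphi(x_i'))/2$. Then $W_i=\varphi_iv_i$ and
\[
\Psi\,\bar d_{X^2/2}\,\Psi^{-1}
=\sum_{i\geq2}\varphi_i(v_i-v_1)\frac{\partial}{\partial\eta_i}
=\bar d_W-v_1\bar d_\varphi .
\]
The element $v_1$ lies in $(x_1,x_1')$, so the last term induces zero on the
cohomology of $d_+$. Thus $\Psi$ induces an isomorphism of the completed
complexes which preserves $A$.
\end{proof}

\begin{thm}\label{thm:S}
Let $K$ be a knot and let $\mu$ be the largest value of $|Q+A|$ on $V$. Then
\[
|s_N(K)-(N-1)S(K)|\leq\mu\qquad\text{for all }N\geq2,
\]
and $s_N(K)-(N-1)S(K)$ is constant for $N\gg0$. Consequently
$S=\lim_Ns_N/(N-1)$ is a homomorphism on the smooth concordance group, and
$|S(K)|\leq2g_4(K)$, with $S(K)=2g_4(K)$ for positive knots.
\end{thm}

\begin{proof}
Let $W'=X^N-\lambda$.

\step{A finite model} Let $\HH'(M)$ be the cohomology of $d_+$ on
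$M\otimes\Lambda(\eta)$, so that $\HH=\HH'\otimes\Lambda(\xi_1)$. The total
complex of Lemma~\ref{lem:res} is the cone of $x_1^N-\lambda$ on
$(\HH'(F)[\lambda],d_F+\bar d_W)$. It is therefore quasi-isomorphic to
$(\HH'(F),d_F+\bar d_W)$, with $\lambda$ acting as $x_1^N$.

The relations defining the $B_i$ and the maps $d_F$ and $d_+$ can be written in
terms of differences of variables. Subtracting $b=x_1$ from all variables thus
gives $\HH'(F)=\rHH(F)[b]$, and by Taylor's formula $\bar d_W$ becomes
\[
\partial=\sum_{k\geq1}\binom Nk b^{N-k}\partial_k,\qquad
\partial_k=\bar d_{X^{k+1}/(k+1)} .
\]
The operator $\partial_k$ is independent of $N$. It lowers $A$ by $2$ and
raises $Q$ by $2k$.

Choose a homogeneous deformation retraction of $(\rHH(F),d_F)$ onto $V$, with
inclusion $\iota$, projection $\pi$ and homotopy $h$. By the perturbation
lemma, our complex is homotopy equivalent over $\bC[b]$ to $V[b]$ with
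differential $\sum_{r\geq0}\pm\pi\partial(h\partial)^r\iota$. The sum is finite
because $A$ is bounded. Let $D(N)$ be this differential at $b=1$. Since $Q$ is
bounded on $V$, only finitely many products of the $\partial_k$ contribute,
independently of $N$. So the entries of $D(N)$ are polynomials in $N$.

\step{Two filtrations} Fix a homogeneous basis of $V$. Call a set of basis
vectors \emph{essential} if its span contains a cycle of $D(N)$ which is not a
boundary. A basis vector has $q$-degree $Q+NA-N+1$ in $V[b]$. A homogeneous
class is non-torsion exactly when it is non-zero at $b=1$. Hence $s_N(K)$ is
the least $s$ such that $\{Q+NA\leq s\}$ is essential.

On the other hand, $(V,D(N))$ with its filtration by $A$ is equivalent to
$\bar C_{\widetilde W}$, where $\widetilde W'=(X+1)^N-1$ and
$\widetilde W(0)=0$. By Lemma~\ref{lem:morse}, $S(K)$ is the least $s$ such
that $\{A\leq s\}$ is essential. The functions $Q+NA$ and $(N-1)A$ differ by at
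most $\mu$ on the basis, and the inequality follows.

\step{Stabilization} Let $V_0$ be the span of a set of basis vectors. The
dimensions of its intersections with the kernel and the image of $D(N)$ are
determined by ranks of submatrices of $D(N)$. These ranks are constant for
$N\gg0$, so the collection of essential sets is eventually constant. So is the
ordering of the basis by $Q+NA$. Hence there is a single basis vector $v$ with
$s_N(K)=Q(v)+NA(v)$ for $N\gg0$, and the inequality forces $A(v)=S(K)$.

The remaining claims follow from the properties of the $s_N$ by passing to the
limit.
\end{proof}

The homomorphism $S$ differs from the Rasmussen invariant $s_2$. For the
pretzel knot $P(5,-3,2)$, Lewark \cite{Le} showed that $s_2=2$ and that
$s_N\in\{0,2\}$ for all $N\geq3$, in our normalization. So $S=0$ for this knot.

\begin{thebibliography}{99}
\bibitem{AK} K.~Aomoto and M.~Kita, \emph{Theory of hypergeometric functions},
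Springer, 2011.
\bibitem{BGHW} W.~Ballinger, E.~Gorsky, M.~Hogancamp and J.~Wang, Stable
deformed $\mathfrak{gl}_N$ homology of torus knots, arXiv:2507.00175.
\bibitem{CG} A.~Chandler and E.~Gorsky, Structures in HOMFLY-PT homology,
arXiv:2209.13058.
\bibitem{CE} T.~Chmutova and P.~Etingof, On some representations of the
rational Cherednik algebra, Represent. Theory 7 (2003).
\bibitem{DS} L.~van den Dries and K.~Schmidt, Bounds in the theory of
polynomial rings over fields. A nonstandard approach, Invent. Math. 76 (1984).
\bibitem{DGR} N.~Dunfield, S.~Gukov and J.~Rasmussen, The superpolynomial for
knot homologies, Experiment. Math. 15 (2006).
\bibitem{Go} B.~Gornik, Note on Khovanov link cohomology, arXiv:math/0402266.
\bibitem{GIKV} S.~Gukov, A.~Iqbal, C.~Koz\c{c}az and C.~Vafa, Link homologies
and the refined topological vertex, Comm. Math. Phys. 298 (2010).
\bibitem{GSV} S.~Gukov, A.~Schwarz and C.~Vafa, Khovanov--Rozansky homology and
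topological strings, Lett. Math. Phys. 74 (2005).
\bibitem{Kh} M.~Khovanov, Triply-graded link homology and Hochschild homology
of Soergel bimodules, Internat. J. Math. 18 (2007).
\bibitem{KRW} M.~Khovanov, L.-H.~Robert and E.~Wagner, A foamy approach to
Soergel bimodules, arXiv:2603.22957.
\bibitem{KhR1} M.~Khovanov and L.~Rozansky, Matrix factorizations and link
homology, Fund. Math. 199 (2008).
\bibitem{KhR2} M.~Khovanov and L.~Rozansky, Matrix factorizations and link
homology II, Geom. Topol. 12 (2008).
\bibitem{KhR3} M.~Khovanov and L.~Rozansky, Positive half of the Witt algebra
acts on triply graded link homology, Quantum Topol. 7 (2016).
\bibitem{Le} L.~Lewark, Rasmussen's spectral sequences and the
$\mathfrak{sl}_N$-concordance invariants, Adv. Math. 260 (2014).
\bibitem{Lo1} A.~Lobb, A slice genus lower bound from $sl(n)$
Khovanov--Rozansky homology, Adv. Math. 222 (2009).
\bibitem{Lo2} A.~Lobb, A note on Gornik's perturbation of Khovanov--Rozansky
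homology, Algebr. Geom. Topol. 12 (2012).
\bibitem{MV} M.~Mackaay and P.~Vaz, The diagrammatic Soergel category and
$sl(N)$-foams, for $N\geq4$, arXiv:0911.2485.
\bibitem{Mo} P.~Monsky, The Hilbert--Kunz function, Math. Ann. 263 (1983).
\bibitem{PS} C.~Peskine and L.~Szpiro, Dimension projective finie et
cohomologie locale, Publ. Math. IH\'ES 42 (1973).
\bibitem{Ra} J.~Rasmussen, Some differentials on Khovanov--Rozansky homology,
Geom. Topol. 19 (2015).
\bibitem{Ro} R.~Rouquier, Categorification of the braid groups,
arXiv:math/0409593.
\bibitem{Se} A.~Seidenberg, Differential ideals in rings of finitely generated
type, Amer. J. Math. 89 (1967).
\bibitem{We} B.~Webster, Khovanov--Rozansky homology via a canopolis formalism,
Algebr. Geom. Topol. 7 (2007).
\bibitem{WW} B.~Webster and G.~Williamson, A geometric model for Hochschild
homology of Soergel bimodules, Geom. Topol. 12 (2008).
\bibitem{Wu1} H.~Wu, On the quantum filtration of the Khovanov--Rozansky
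cohomology, Adv. Math. 221 (2009).
\bibitem{Wu2} H.~Wu, Equivariant Khovanov--Rozansky homology and Lee--Gornik
spectral sequence, Quantum Topol. 6 (2015).
\end{thebibliography}

\end{document}
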